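\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
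\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\SL}{\operatorname{SL}}

\title{Fano fivefolds of degree 71 with a $\Gm$-action\\
and new prime Fano fourfolds of K3 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a new family of Fano fourfolds of K3 type with Picard number one, as hyperplane
sections of explicit Fano fivefolds with a $\Gm$-action, and describe their cohomology and periods.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties in this paper are complex. A smooth Fano fourfold $Y$ is \emph{prime} if
$\Pic(Y)=\ZZ K_Y$, and it is \emph{of K3 type} if $h^{3,1}(Y)=1$. Fourfolds of K3 type are the main
testing ground for the rationality problem, and they are closely tied to hyperk\"ahler manifolds.
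Many families are known (see~\cite{BFMT}), most of them blowups of simpler varieties. To our
knowledge, only three known families have Picard number one: cubic fourfolds~\cite{Has},
Gushel--Mukai fourfolds~\cite{DIM}, and the fourfolds of type (c5) and degree~$66$ found by
K\"uchle in 1995~\cite{Kue,Kuz16}. For the known prime Fano fourfolds in general, see~\cite{Kue,Fra}.

Here we construct a fourth family. Our starting point is the work of Kuznetsov, Prokhorov, and
Shramov~\cite{KP,KPS}, where prime Fano threefolds with a $\Gm$-action are built from the
three-dimensional quadric and from the quintic del Pezzo threefold. We show that these two threefolds
are also the extremal fixed components of a $\Gm$-action on a Fano fivefold of index two. The new
fourfolds are its hyperplane sections. The precise statement needs the following notation.

Let $V=\Sym^4\CC^2$, with its $\SL_2$-invariant symmetric form $\langle\ ,\ \rangle$, and let
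$A\subset\Lambda^2V^\vee$ be the net of skew forms $\langle av,v'\rangle$, where
$a\in\mathfrak{sl}_2$. All nonzero forms in $A$ have rank~$4$. The subspaces isotropic for $A$ form
the smooth quintic del Pezzo threefold $Z\subset\Gr(2,V)$.

Let $H$ be a two-dimensional space with basis $e_1,e_2$ and dual basis $t_1,t_2$. Choose an
isomorphism $\alpha\colon\Sym^2H\to A$, set $\omega_{ij}=\alpha(e_ie_j)$, and define two $3$-forms
on $V\oplus H$ by
\begin{equation}\label{eq:theta}
\theta_1=\omega_{11}\wedge t_1+\omega_{12}\wedge t_2,
\qquad
\theta_2=\omega_{12}\wedge t_1+\omega_{22}\wedge t_2 .
\end{equation}
Their span does not depend on the basis of $H$. Let $\widehat X\subset\Gr(4,V\oplus H)$ be the scheme
of subspaces on which both forms vanish. It contains $\Pi=\Gr(4,V)\cong\PP^4$. We set
\begin{equation}\label{eq:X}
X=X(\alpha)=\overline{\widehat X\setminus\Pi}\subset\Gr(4,7),
\end{equation}
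and write $L$ for the Pl\"ucker class. The group $\Gm$ acts with weight $0$ on $V$ and weight $1$
on~$H$, and it preserves $X$.

\begin{theorem}\label{main}
For all $\alpha$ in a nonempty Zariski open set the following statements hold.
\begin{enumerate}
\item[\rm(i)]
The variety $X$ is a smooth Fano fivefold with $\Pic(X)=\ZZ L$, $-K_X=2L$, and $L^5=71$. Its fixed
locus consists of $Z$, a smooth rational curve of degree $7$, and a smooth quadric threefold.
\item[\rm(ii)]
Every smooth $Y\in|L|$ is a prime Fano fourfold of K3 type, with
\[
K_Y^4=71,\qquad h^0(-K_Y)=21,\qquad b_3(Y)=0,\qquad h^{3,1}(Y)=1,\qquad h^{2,2}(Y)=23 .
\]
The orthogonal complement $H^4(Y,\ZZ)_\van$ of $H^4(X,\ZZ)$ in $H^4(Y,\ZZ)$ is isometric to
\[
\Lambda=E_8^{\oplus2}\oplus
\begin{pmatrix}0&1\\1&0\end{pmatrix}^{\oplus2}\oplus\begin{pmatrix}2&1\\1&4\end{pmatrix},
\]
a lattice of discriminant $7$.
\item[\rm(iii)]
Every such $Y$ has finite automorphism group and a smooth deformation space of dimension~$24$.
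The period map from this space to the $20$-dimensional period domain of $\Lambda$ is a submersion.
\item[\rm(iv)]
A general $Y\in|L|$ is unirational, and a very general one is not rational.
\end{enumerate}
\end{theorem}

The Hodge structures obtained in this way do not, in general, come from K3 surfaces, cubic
fourfolds, or Gushel--Mukai fourfolds (Corollary~\ref{cor:hodge}). Up to sign, $\Lambda$ is the
primitive lattice of polarized hyperk\"ahler fourfolds of $\mathrm{K3}^{[2]}$-type of degree $14$
and divisibility~$2$, see~\cite[\S3]{DM}.

We prove part (i) in Propositions~\ref{prop:smooth} and~\ref{prop:degree}, and parts (ii), (iii),
and (iv) in Propositions~\ref{prop:hodge}, \ref{prop:periods}, and~\ref{prop:rationality}.
The irrationality statement is an application of the criterion of Benedetti, Fay, Gu\'er\'e, Manivel,
and Perrin~\cite{BFGMP}; nothing else depends on that criterion.

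\section{The fivefolds}
\label{section:fivefolds}

Two general $3$-forms on $\CC^7$ cut out a fourfold in $\Gr(4,7)$, namely K\"uchle's fourfold of
type~(c3). The forms~\eqref{eq:theta} cut out something larger because they satisfy the relation
\begin{equation}\label{eq:syzygy}
\theta_1\wedge t_1+\theta_2\wedge t_2=0 .
\end{equation}
We study their zero locus near the fixed points of $\Gm$.

Denote by $\cW$, $\cU$, and $\cV_4$ the tautological subbundles on $\Gr(4,V\oplus H)$, $Z$,
and~$\Pi$. Away from $\Pi$ the linear forms $t_1,t_2$ do not both vanish on $\cW$, so the map
\begin{equation}\label{eq:kernel}
(\Lambda^3\cW^\vee)^{\oplus2}\longrightarrow\Lambda^4\cW^\vee,
\qquad(\eta_1,\eta_2)\longmapsto\eta_1\wedge t_1+\eta_2\wedge t_2
\end{equation}
is surjective. By~\eqref{eq:syzygy} the scheme $\widehat X\setminus\Pi$ is the zero locus of a
section of its kernel, a bundle of rank~$7$ with first Chern class $5L$. Hence
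$\widehat X\setminus\Pi$ has dimension at least $5$ at every point.

The matrix $(\omega_{ij})$ defines a skew form $\omega$ on the ten-dimensional space $H\otimes V$.

\begin{lemma}\label{lemma:source}
Assume that $\omega$ is nondegenerate. Then the open subscheme of $\widehat X$ where $\cW\to H$ is
surjective is the total space of a rank two bundle $\cN$ on $Z$, and there is an exact sequence
\begin{equation}\label{eq:N}
0\to H\otimes\cU\xrightarrow{\ \omega\ }H^\vee\otimes\cU^\perp\to\cN^\vee\to0 .
\end{equation}
The group $\Gm$ acts on the fibers of $\cN$ with weight $-1$.
\end{lemma}

\begin{proof}
A subspace $W$ surjecting onto $H$ is spanned by $U=W\cap V\in\Gr(2,V)$ and vectors $e_j+v_j$, where
$v_1,v_2\in V/U$. For $u,u'\in U$ we have
\[
\theta_i(u,u',e_j+v_j)=\omega_{ij}(u,u'),
\qquad
\theta_i(u,e_1+v_1,e_2+v_2)=\omega_{i2}(u,v_1)-\omega_{i1}(u,v_2).
\]
The first group of equations defines $Z$. The second says that $e_2\otimes v_1-e_1\otimes v_2$ lies
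in the kernel $\cN$ of the map $H\otimes V/\cU\to H^\vee\otimes\cU^\vee$ induced by $\omega$. Up to
sign, the transpose of this map is the first arrow of~\eqref{eq:N}, which is injective at every point
because $\omega$ is nondegenerate. Finally, $\Hom(H,V/U)$ has weight $-1$.
\end{proof}

\begin{lemma}\label{lemma:middle}
The fixed points $W\in\widehat X$ with $\dim(W\cap H)=1$ form a curve $C\cong\PP(H)$. The scheme
$\widehat X$ is smooth of dimension $5$ along $C$, and the normal weights of $C$ are $(-1,-1,1,1)$.
\end{lemma}

\begin{proof}
After a change of basis in $H$ we may write $W=V_3\oplus\CC e_1$, with $V_3\subset V$. Then
$W\in\widehat X$ if and only if $V_3$ is isotropic for $\omega_{11}$ and $\omega_{12}$. This pencil
has constant rank $4$, so its Kronecker normal form is
\[
\omega_{11}=x_1\wedge y_1+x_2\wedge y_2,\qquad\omega_{12}=x_2\wedge y_1+x_3\wedge y_2 .
\]
A three-dimensional isotropic subspace contains the kernels of all forms of the pencil, and these
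kernels span $\{y_1=y_2=0\}$. So there is exactly one such $V_3$, and $C\to\PP(H)$ is bijective.

The tangent space to $\widehat X$ at $W$ is a graded subspace of the tangent space to the
Grassmannian. We bound its three pieces.

In weight $0$ the ambient space is $\Hom(V_3,V/V_3)\oplus\Hom(\CC e_1,H/\CC e_1)$. An element of the
first summand is a pair $\dot y_1,\dot y_2\in V_3^\vee$, and it is tangent to $\widehat X$ only if
\[
x_1\wedge\dot y_1+x_2\wedge\dot y_2=x_2\wedge\dot y_1+x_3\wedge\dot y_2=0 .
\]
By Cartan's lemma both $\dot y_i$ then lie in $\langle x_1,x_2\rangle\cap\langle x_2,x_3\rangle=\CC x_2$,
and substitution shows that they vanish. So this piece has dimension at most $1$.

In weight $1$ the ambient space is $\Hom(V_3,H/\CC e_1)=V_3^\vee$. For a tangent vector $x$ the
equation $\theta_2=0$ gives $\omega_{22}|_{V_3}\wedge x=0$. We have $\omega_{22}|_{V_3}\ne0$, since $Z$
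contains no planes. So this piece has dimension at most $2$.

In weight $-1$ the ambient space $\Hom(\CC e_1,V/V_3)$ has dimension $2$.

Since $\dim_W\widehat X\ge5$, all three bounds are attained and $\widehat X$ is smooth at $W$.
\end{proof}

\begin{corollary}\label{cor:off}
If $\omega$ is nondegenerate, then $\widehat X\setminus\Pi$ is smooth of pure dimension $5$.
\end{corollary}

\begin{proof}
The orbit closure of $W$ contains $(W\cap V)\oplus\mathrm{pr}_H(W)$. For $W\notin\Pi$ this is a
point of $Z$ or of~$C$. The locus where $\widehat X$ is smooth of dimension $5$ is open and
invariant, and it contains $Z$ and $C$ by the two lemmas.
\end{proof}

It remains to look at a neighborhood of $\Pi$. A subspace $W$ with $W\cap H=0$ is the graph of a map
$x=(x_1,x_2)\colon V_4\to H$, where $V_4\in\Pi$, and
\[
\theta_i|_W=\sum\nolimits_j\omega_{ij}|_{V_4}\wedge x_j .
\]
Thus $W\in\widehat X$ if and only if $x$ lies in the kernel of the skew form
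\begin{equation}\label{eq:mu}
\mu\colon\Lambda^2(H\otimes\cV_4^\vee)\to\Lambda^4\cV_4^\vee=\cO_\Pi(1),
\qquad
\mu(x,x')=\sum\nolimits_{i,j}\omega_{ij}\wedge x_j\wedge x'_i .
\end{equation}
The bundle $H\otimes\cV_4^\vee$ has rank $8$ and degree $2$, so $\Pf(\mu)$ is a section of
$\cO_\Pi(2)$. If $\omega$ is nondegenerate this section is not zero: otherwise the kernels of $\mu$
would sweep out a subvariety of $\widehat X$ of dimension at least $6$, contrary to
Corollary~\ref{cor:off}. We call $\alpha$ \emph{admissible} if $\omega$ is nondegenerate and the
quadric
\[
Q=\{\Pf(\mu)=0\}\subset\Pi
\]
is smooth. This is an open condition.

\begin{lemma}\label{lemma:symmetric}
Let $H$ be the standard representation of\/ $\SL_2$. An $\SL_2$-equivariant isomorphism
$\alpha_0\colon\Sym^2H\to A$ is admissible.
\end{lemma}

\begin{proof}
The invariant forms on $H$ and $V$ turn $\omega$ into a nonzero equivariant endomorphism of
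$H\otimes V=\Sym^5H\oplus\Sym^3H$. It lies in $\mathfrak{sl}(H)\otimes\mathfrak{so}(V)$, so it is
traceless. Hence it acts on both summands by nonzero scalars. Now $\Pf(\mu)$ is a nonzero invariant
quadratic form on an irreducible representation, so it is nondegenerate.
\end{proof}

\begin{proposition}\label{prop:smooth}
Let $\alpha$ be admissible. Then $X$ is a smooth connected fivefold with fixed locus
$Z\sqcup C\sqcup Q$. We have $\Pic(X)=\ZZ L$ and $-K_X=2L$. The cohomology of $X$ is torsion free and
of Hodge type $(p,p)$, and the even Betti numbers are $1,1,3,3,1,1$.
\end{proposition}

\begin{proof}
At a point where $\mu$ has corank at least $4$ its Pfaffian vanishes to order at least~$2$. So $\mu$
has corank exactly $2$ along $Q$, and its kernel is a rank two bundle $\cK$ on $Q$, of weight~$1$.
In the chart $W\cap H=0$ the support of $\widehat X$ is $\Pi\cup\Tot(\cK)$, so there $X$ coincides
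with $\Tot(\cK)$. Together with Corollary~\ref{cor:off} this proves that $X$ is smooth and describes
the fixed locus. Every connected component of $X$ contains a fixed component without positive normal
weights. Only $Z$ has this property, so $X$ is connected.

By the Bia{\l}ynicki-Birula decomposition~\cite{BB}, the complement of $\Tot(\cN)$ in $X$ is the
union of $Q$ and an $\mathbb{A}^2$-bundle over $C$, and
\[
H^k(X,\ZZ)\cong H^k(Z,\ZZ)\oplus H^{k-4}(C,\ZZ)\oplus H^{k-4}(Q,\ZZ).
\]
This gives the statements on cohomology. The complement has codimension $2$, so
$\Pic(X)=\Pic(Z)=\ZZ L$. Finally, adjunction for the kernel of~\eqref{eq:kernel} gives $K_X=-7L+5L$
on $X\setminus Q$, and therefore on $X$.
\end{proof}

The same local descriptions show that the varieties $X(\alpha)$ form a smooth projective family over
the set of admissible $\alpha$. From now on $\alpha$ is admissible.

\section{Cohomology}
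\label{section:cohomology}

We write $h$ for the restriction of $L$ to a fixed component. We will use some standard properties
of $Z$. First, $-K_Z=2h$, $h^3=5$, and $c_2(\cU)\cdot h=2$. For a bundle $\cF$ with $c_1(\cF)=dh$ the
Riemann--Roch formula reads
\begin{equation}\label{eq:rr}
\chi(Z,\cF(-1))=\ch_3(\cF)+d/6 .
\end{equation}
Next, $(\cU,\cO,\cU^\vee,\cO(1))$ is an exceptional collection and $H^\bullet(Z,\cU^\vee)=V^\vee$,
see~\cite{Orl}. Using the tautological sequences and Serre duality, we see that $\cU$, $\cU^\perp$,
$\cU(-1)$, $\cU^\perp(-1)$, and $(V/\cU)(-1)$ are acyclic, that is, have no cohomology in any degree.
From~\eqref{eq:N} we then get
\begin{equation}\label{eq:N-facts}
c_1(\cN)=0,\qquad c_2(\cN)\cdot h=2,\qquad\cN\cong\cN^\vee,\qquad
H^\bullet(Z,\cN)=H^\bullet(Z,\cN(-1))=0 .
\end{equation}
These vanishings also imply, by Hoppe's criterion, that $\cU$, $V/\cU$, and $\cN$ are slope stable.
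On the quadric, adjunction gives $c_1(\cK)=-h$.

\begin{proposition}\label{prop:degree}
We have $L\cdot C=7$ and $L^5=71$. The form $(a,b)\mapsto a\cdot b\cdot L$ on $H^4(X,\ZZ)$ has
discriminant $7$.
\end{proposition}

\begin{proof}
We compute in $\Gm$-equivariant cohomology. Let $\lambda$ be the class of the character of
weight~$-1$, and set $\xi=c_1(\cW^\vee)-\lambda$ and $c=c_2(\cW^\vee)$. The bundle $\cW$ restricts to
$\cU\oplus(H\otimes\cO)$ on $Z$, to $\cV_4$ on $Q$, and to the sum of a rank three bundle of weight $0$
and $\cO_{\PP(H)}(-1)$ on $C$. With $d=L\cdot C$ and $p$ the class of a point of $C$, we obtain the
following restrictions:
\[
\begin{array}{c|ccc}
 & Z & C & Q\\ \hline
\xi & \lambda+h & dp & -\lambda+h\\
c & \lambda^2+2h\lambda+c_2(\cU) & (d-1)p\lambda & h^2\\
{[Z]} & \lambda^2+c_2(\cN) & 0 & 0\\
{[Q]} & 0 & 0 & \lambda^2+h\lambda+c_2(\cK)
\end{array}
\]
The space $H^4_{\Gm}(X,\QQ)$ has dimension $3+1+1=5$. Map it to $\QQ^5$ by taking the coefficients of
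$\lambda^2$ on $Z$, $C$, $Q$, and the coefficients of $h\lambda$ on $Z$, $Q$. The classes $\xi^2$,
$[Z]$, $[Q]$, $\lambda\xi$, $\lambda^2$ go to
\[
(1,0,1,2,-2),\quad(1,0,0,0,0),\quad(0,0,1,0,1),\quad(1,0,-1,1,1),\quad(1,1,1,0,0).
\]
These vectors are independent, so the map is an isomorphism. As $c$ goes to $(1,0,0,2,0)$, we have
\begin{equation}\label{eq:relation}
7c=4\xi^2-3[Z]+2[Q]+6\lambda\xi .
\end{equation}
On $C$ this relation gives $7(d-1)=6d$, so $d=7$. On $Q$ it gives $2c_2(\cK)=3h^2$, so
$c_2(\cK)\cdot h=3$.

Since $\xi^5$ vanishes on $C$, the localization formula with $\lambda=1$ yields
\begin{align*}
L^5&=\int_Z\frac{(h+1)^5}{1+c_2(\cN)}+\int_Q\frac{(h-1)^5}{1+h+c_2(\cK)}\\
&=\int_Z\bigl(10h^3-5hc_2(\cN)\bigr)+\int_Q\bigl(26h^3-7hc_2(\cK)\bigr)=40+31=71 .
\end{align*}
The Gram matrix of the classes $L^2$, $[Z]$, $[Q]$ is therefore
\[
\begin{pmatrix}71&5&2\\5&2&0\\2&0&3\end{pmatrix},
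\]
with determinant $343=7^3$. So they span a sublattice of index $1$ or $7$ in $H^4(X,\ZZ)$. Setting
$\lambda=0$ in~\eqref{eq:relation} shows that this sublattice does not contain $c_2(\cW^\vee)$. Thus
the index is $7$, and the discriminant is $7$.
\end{proof}

For the cohomology of vector bundles we use the following known tool, see~\cite[\S2]{Tel}
and~\cite{Wu}. A subscript $k$ denotes the part of weight $k$.

\begin{lemma}\label{lemma:weights}
Let $\Gm$ act on a smooth projective variety $M$, and let $\cF$ be an equivariant vector bundle. For a
fixed component $B$ let $N_B^+$ and $N_B^-$ be the parts of its normal bundle of positive and negative
weight, and let $\nu_B$ be the rank of $N_B^+$. For every $k$ there is a spectral sequence converging
to $H^q(M,\cF)_k$ whose initial terms of total degree $q$ add up to
\[
\bigoplus_B H^{q-\nu_B}\Bigl(B,\
\bigl(\cF|_B\otimes\det N_B^+\otimes\Sym^\bullet(N_B^+\oplus(N_B^-)^\vee)\bigr)_k\Bigr).
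\]
It is equivariant for any connected group that acts on $(M,\cF)$ and commutes with $\Gm$.
\end{lemma}

\begin{proof}
Consider the Bia{\l}ynicki-Birula strata, which are affine bundles over the components $B$, with
normal directions $N_B^+$. The cohomology of $\cF$ is computed by its local cohomology along these
strata. Filter the latter by the order of the pole along the stratum, and then by the order of
vanishing along $B$. In each weight these filtrations are finite, and their factors are as stated.
\end{proof}

The lemma applies equally to the inverse action, which exchanges $N_B^+$ and $N_B^-$. On $X$ we
linearize $\cO_X(1)$ by the class $\xi$, so that its weights on $Z$, $C$, $Q$ are $-1$, $0$, $1$.
For the given action, the terms coming from $Z$ have weights at least the smallest weight of
$\cF|_Z$, while the terms coming from $C$ and $Q$ have weights at least $2$ more than the smallest
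weight of $\cF$ on that component. For the inverse action there are symmetric upper bounds, with $Z$
and $Q$ exchanged.

For instance, take $\cF=\cO_X(1)$. Only the weights $-1$, $0$, $1$ occur in its cohomology, and they
contribute $H^\bullet(Z,\cO(1))$, $H^\bullet(Z,\cN(1))$, and $H^\bullet(Q,\cO(1))$. By Kodaira
vanishing and~\eqref{eq:rr},
\begin{equation}\label{eq:22}
h^0(X,\cO_X(1))=7+10+5=22 .
\end{equation}

The next vanishing is the reason why the hyperplane sections are of K3 type.

\begin{proposition}\label{prop:tangent}
We have $H^\bullet(X,T_X(-1))=0$.
\end{proposition}

\begin{proof}
The weights of $T_X(-1)$ are $0,1$ on $Z$, they are $-1,0,1$ on $C$, and they are $-1,0$ on~$Q$. So
the only term of weight $k\le0$ in Lemma~\ref{lemma:weights} is $H^\bullet(Z,\cN(-1))$, which vanishes
by~\eqref{eq:N-facts}. For the inverse action there are no terms of weight $k>0$.
\end{proof}

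The period map is governed by the bundle $\Lambda^2T_X(-1)\cong\Omega^3_X(1)$. We first compute the
contribution of $Z$ to its cohomology.

\begin{lemma}\label{lemma:TN}
The bundle $T_Z\otimes\cN(-1)$ has $H^0=H^2=0$ and Euler characteristic $-10$.
\end{lemma}

\begin{proof}
We have $\ch_3(T_Z)=-10/3$. So $T_Z\otimes\cN$ has $c_1=4h$ and $\ch_3=-20/3-4$, and the Euler
characteristic follows from~\eqref{eq:rr}.

Set $\cP=\cU\otimes V/\cU$. The normal sequence of $Z$ in $\Gr(2,V)$ can be written as
\[
0\to T_Z(-1)\to\cP\to\cO^{\oplus3}\to0 .
\]
As $\cN$ is acyclic, we may replace our bundle by $\cP\otimes\cN$. Tensor products of stable bundles
are semistable. Measuring slopes in multiples of $h$, a semistable bundle has $H^0=0$ if its slope is
negative, and $H^3=0$ if its slope exceeds $-2$. Hence
\[
H^0(\cP\otimes\cN)=H^3(\cP\otimes\cU)=H^3(\cU\otimes\cU\otimes\cU^\perp)=0,
\]
the slopes being $-1/6$, $-2/3$, and $-4/3$. By~\eqref{eq:N} it is now enough to show that
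$H^2(\cP\otimes\cU^\perp)=0$. By the last vanishing above, this space is a quotient of
$V\otimes H^2(\cU\otimes\cU^\perp)$, and $H^2(\cU\otimes\cU^\perp)=H^1(\cU\otimes\cU^\vee)=0$.
\end{proof}

\begin{proposition}\label{prop:omega}
For all $\alpha$ in a Zariski open neighborhood of $\alpha_0$, the space $H^q(X,\Omega^3_X(1))$
vanishes for $q\ne1$ and has dimension $4$ for $q=1$.
\end{proposition}

\begin{proof}
Set $\cF=\Lambda^2T_X(-1)$. By Nakano vanishing, $H^q(X,\cF)=0$ for $q\ge3$. The weights of $\cF$ lie
between $-1$ and $1$ on $Z$ and $Q$, and between $-2$ and $2$ on $C$.

In Lemma~\ref{lemma:weights} the only term of negative weight comes from
$(\det\cN)(-1)=\cO_Z(-1)$. For the inverse action the only term of positive weight comes from
$(\det\cK)(-1)=\cO_Q(-2)$. Both bundles are acyclic, so all the cohomology of $\cF$ has weight $0$.
The terms of weight $0$ and degree $q$ are
\begin{equation}\label{eq:terms}
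H^q(Z,T_Z\otimes\cN(-1)),\qquad H^q(Z,\cN^\vee(-1))=0,\qquad H^{q-2}(C,(\det N_{C/X})(-1)).
\end{equation}
The line bundle on $C$ has degree $(14-2)-7=5$. By Lemma~\ref{lemma:TN} we get $H^0(X,\cF)=0$ and
$\chi(\cF)=-10+6=-4$. By semicontinuity, it remains to prove that $H^2(X,\cF)=0$ for $\alpha=\alpha_0$.

In this case $\SL_2$ acts on $X$ and commutes with $\Gm$. By~\eqref{eq:terms} and
Lemma~\ref{lemma:TN}, the module $H^2(X,\cF)$ is either zero or $\Sym^5H$. To exclude the second
possibility we apply Lemma~\ref{lemma:weights} to the diagonal torus of $\SL_2$.

Let $v_4,v_2,v_0,v_{-2},v_{-4}\in V$ be weight vectors, and let $e_+\in H$ have weight $1$. The
diagonal torus has ten fixed points on $Z\sqcup C\sqcup Q$. Five of them are listed below. The other
five are their images under the Weyl group, and have opposite weights.
\[
\begin{array}{c|l|c|l}
 & W & \text{weight of }\cO(-1) & \text{weights of }T_X\\ \hline
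C & \langle v_4,v_2,v_0,e_+\rangle & 7 & -5,\,-3,\,-3,\,-2,\,-1\\
Z & \langle v_4,v_2\rangle\oplus H & 6 & -6,\,-4,\,-2,\,-1,\ 1\\
Z & \langle v_4,v_0\rangle\oplus H & 4 & -8,\,-3,\,-2,\ 2,\ 3\\
Q & \langle v_4,v_2,v_0,v_{-2}\rangle & 4 & -6,\,-4,\,-2,\ 1,\ 3\\
Q & \langle v_4,v_2,v_0,v_{-4}\rangle & 2 & -6,\,-3,\,-2,\ 2,\ 5
\end{array}
\]
In the first three rows, the tangent weights are those of the Grassmannian with the weights of the
kernel of~\eqref{eq:kernel} removed. In the last two rows the even weights are those of $T_Q$. The
odd ones are those of $\cK$, and they are read off from the exact sequence on $Q$
\[
0\to\cK\to H\otimes\cV_4^\vee\xrightarrow{\ \mu\ }H^\vee\otimes\cV_4(1)\to\cK^\vee(1)\to0 .
\]

Every component of the fixed locus of the diagonal torus contains a $\Gm$-fixed point, and no weight
in the table is zero. So these ten points are all its fixed points. Only the points with exactly two
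positive weights contribute to $H^2(X,\cF)$, and these are the last three rows. The smallest weight
such a point can contribute is the sum of the weight of $\cO(-1)$, the two smallest tangent weights,
and the two positive ones. This gives
\[
4-11+5=-2,\qquad4-10+4=-2,\qquad2-9+7=0 .
\]
Since $\Sym^5H$ contains the weight $-5$, we conclude that $H^2(X,\cF)=0$.
\end{proof}

\begin{remark}
The table gives an independent check of the degree. Localization at the ten points yields
\[
L^5=2\left(\frac{7^5}{90}-\frac{6^5}{48}+\frac{4^5}{288}+\frac{4^5}{144}+\frac{2^5}{360}\right)=71 .
\]
\end{remark}

\section{Hyperplane sections}
\label{section:sections}

Let $Y\in|L|$ be a smooth divisor; such divisors exist because $L$ is very ample. By adjunction and
the Lefschetz theorem, $-K_Y=L|_Y$ generates $\Pic(Y)$ and $b_3(Y)=0$. By
Proposition~\ref{prop:degree} and~\eqref{eq:22} we have $K_Y^4=71$ and $h^0(-K_Y)=21$.

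\begin{proposition}\label{prop:hodge}
We have $h^{3,1}(Y)=1$, $h^{2,2}(Y)=23$, and $H^4(Y,\ZZ)_\van\cong\Lambda$.
\end{proposition}

\begin{proof}
Since $T_X(-2)\cong\Omega^4_X$, Proposition~\ref{prop:tangent} gives
\[
H^q(Y,T_X(-1)|_Y)\cong H^{q+1}(X,\Omega^4_X)=0\qquad\text{for }q\le2 .
\]
Therefore $H^1(Y,\Omega^3_Y)=H^1(Y,T_Y(-1))$ is one-dimensional. It is spanned by the extension
class~$\eta$ of the twisted normal sequence
\begin{equation}\label{eq:normal}
0\to T_Y(-1)\to T_X(-1)|_Y\to\cO_Y\to0 .
\end{equation}

To find $h^{2,2}(Y)$ we use the identity of Libgober and Wood~\cite{LW}: on a smooth projective
variety of dimension $n$ one has
\[
c_1c_{n-1}=\sum_{p,q}(-1)^{p+q}h^{p,q}\Bigl(6\bigl(p-\tfrac n2\bigr)^2-\tfrac n2\Bigr).
\]
For $X$ it gives $c_1c_4=86$, so $c_4(X)\cdot L=43$. For $Y$ it gives $c_1c_3=60-2h^{2,2}(Y)$. Also
$c_4(Y)=6+h^{2,2}(Y)$. By the normal sequence,
\[
43=c_4(Y)+c_1c_3(Y)=66-h^{2,2}(Y),
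\]
so $h^{2,2}(Y)=23$.

By the Lefschetz theorem $H^4(Y,\ZZ)$ is torsion free, hence a unimodular lattice, and $H^4(X,\ZZ)$
is a primitive sublattice. So $H^4(Y,\ZZ)_\van$ has rank $22$, and discriminant $7$ by
Proposition~\ref{prop:degree}. It has signature $(20,2)$ by the Hodge--Riemann relations. It is even,
because it is generated by vanishing cycles, which have square $2$. The two nondegenerate quadratic
forms on $\ZZ/7\ZZ$ have different signatures modulo $8$, so its discriminant form is that
of~$\Lambda$. An even indefinite lattice of rank at least $3$ with cyclic discriminant group is
determined by its signature and discriminant form~\cite[Corollary~1.13.3]{Nik}. This proves the last
claim.
\end{proof}

Deformations of a Fano manifold are unobstructed. Consider the exact sequence
\[
0\to T_X(-1)\to T_X(-\log Y)\to T_Y\to0 .
\]
Its first term is acyclic, so the pair $(X,Y)$ and the variety $Y$ have the same deformation space.
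In particular, the classes in $H^4(X,\ZZ)$ remain of type $(2,2)$ on all small deformations of~$Y$.
Thus the line $H^{3,1}$ defines a period map from the deformation space of $Y$ to the period domain
of $\Lambda$, an open subset of the $20$-dimensional quadric in $\PP(\Lambda\otimes\CC)$.

\begin{proposition}\label{prop:periods}
Let $\alpha$ be as in Proposition~\ref{prop:omega}. Then $H^0(Y,T_Y)=0$, $\dim H^1(Y,T_Y)=24$, and
the period map is a submersion at $Y$.
\end{proposition}

\begin{proof}
Set $\cF=\Lambda^2T_X(-1)$ as before. From Proposition~\ref{prop:omega} and the exact sequence
$0\to\Omega^3_X\to\cF\to\cF|_Y\to0$ we get
\[
h^0(\cF|_Y)=0,\qquad h^1(\cF|_Y)=4,\qquad h^2(\cF|_Y)=h^{3,3}(X)=3 .
\]
Since $\Lambda^2T_Y(-1)\cong\Omega^2_Y$, the exterior square of the normal sequence gives
\[
0\to\Omega^2_Y\to\cF|_Y\to T_Y\to0 .
\]
We have $H^1(Y,\Omega_Y^2)=0$, and $H^2(Y,T_Y)=0$ by Nakano vanishing. So $H^0(Y,T_Y)=0$, and there is
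an exact sequence
\[
0\to\CC^4\to H^1(Y,T_Y)\xrightarrow{\ \delta\ }H^2(Y,\Omega^2_Y)\to\CC^3\to0 .
\]
Hence $\delta$ has rank $20$ and $h^1(T_Y)=24$. The map $\delta$ is exterior multiplication by the
class $\eta$ of~\eqref{eq:normal}. Under the identifications of polyvector fields with forms it
becomes, up to sign, contraction with the generator $\eta$ of $H^1(Y,\Omega^3_Y)$. By Griffiths'
formula this is the differential of the period map.
\end{proof}

The automorphism group of a Fano manifold is a linear algebraic group, so that of $Y$ is finite.
This completes the proof of Theorem~\ref{main}(iii).

\begin{corollary}\label{cor:hodge}
Let $Y$ be as in Proposition~\ref{prop:periods} and let $Y'$ be a very general small deformation
of~$Y$. Then $H^4(Y',\QQ)_\van$ is not isomorphic, even up to a Tate twist, to a Hodge substructure
in the cohomology of a projective K3 surface, a cubic fourfold, or a Gushel--Mukai fourfold.
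\end{corollary}

\begin{proof}
The period of $Y'$ is very general. So this Hodge structure is irreducible of rank $22$ and has only
scalar endomorphisms. The transcendental part of a projective K3 surface has rank at most~$21$. For a
cubic or a Gushel--Mukai fourfold, the substructure would have to be the whole vanishing cohomology,
which has rank $22$ and discriminant $3$ or $4$, respectively~\cite{Has,DIM}. An isomorphism would
preserve the intersection forms up to a rational factor. As the rank is even, it would preserve the
discriminant modulo squares, which is impossible.
\end{proof}

For the last part of Theorem~\ref{main} we use the following criterion.

\begin{theorem}[{\cite[Theorem~4.1]{BFGMP}}]\label{theorem:criterion}
Let $Y$ be a smooth Fano fourfold which is a hyperplane section of a smooth Fano fivefold $X$. Assume
that
\[
b_1(Y)=b_3(Y)=0,\qquad h^{3,1}(Y)>h^{3,1}(X),\qquad\dim H^4(Y,\QQ)_\van\ge10+12h^{3,1}(Y),
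\]
and that $H^4(Y,\QQ)_\van$ contains no nonzero Hodge classes. Then $Y$ is not rational.
\end{theorem}

\begin{proposition}\label{prop:rationality}
A general $Y\in|L|$ is birational to a conic bundle over $Z$ and admits a dominant rational map of
degree $2$ from $\PP^4$. A very general $Y\in|L|$ is not rational.
\end{proposition}

\begin{proof}
Write the equation of $Y$ as a sum $s_{-1}+s_0+s_1$ of weight components. On the fibers of
$\Tot(\cN)\to Z$ the section $s_k$ is homogeneous of degree $k+1$. By Bertini's theorem a general
fiber meets $Y$ in an irreducible conic. So the closure of $Y\cap\Tot(\cN)$ in $\PP(\cO\oplus\cN)$ is
a conic bundle over an open subset of $Z$. It has a multisection of degree $2$ at infinity, namely
\[
D=\{s_1=0\}\subset\PP(\cN).
\]
The quotient $(\Tot(\cN)\cap\Tot(\cK))/\Gm$ is an open subset of both $\PP(\cN)$ and $\PP(\cK)$, with
complement of codimension $2$ in each. In $\PP(\cK)$ the equation $s_1=0$ defines the preimage of a
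general hyperplane section of $Q$. Hence $D$ is irreducible and rational. After base change to $D$
the conic bundle acquires a section and becomes rational. This proves the first claim.

By Proposition~\ref{prop:hodge} the numerical assumptions of Theorem~\ref{theorem:criterion} hold.
The monodromy of the family of smooth hyperplane sections acts irreducibly on $H^4(Y,\QQ)_\van$,
see~\cite[Chapter~3]{Voi}. For very general $Y$ the Hodge classes form an invariant subspace. It is
proper because $h^{3,1}(Y)=1$, so it is zero, and the criterion applies.
\end{proof}

\section{Concluding remarks}
\label{section:conclusion}

We end with the origin of the construction and some of its by-products.

\begin{remark}
The bundle $\cN$ is an instanton of charge $2$ on $Z$, and its description by the form $\omega$ is the
monad of~\cite{Kuz12,Fae}. The two geometric quotients $\PP(\cN)$ and $\PP(\cK)$ of open subsets
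of~$X$ differ by a standard flop over $C$, by Lemma~\ref{lemma:middle}. Bundles with the Chern classes
of $\cN$ and $\cK$ both appear in the classification of weak Fano bundles~\cite{FHI1,FHI2}. The idea
of realizing a birational map by a $\Gm$-action on a variety of one dimension more is well known,
see~\cite{Wlo,ORSW}. What is special about this flop is that the resulting variety is smooth and has
Picard number one.
\end{remark}

\begin{remark}
The fivefold $X(\alpha_0)$, with its action of $\SL_2\times\Gm$, has the same place in our family as
the Mukai--Umemura threefold has in the family of~\cite{KP}. Moreover, every $X(\alpha)$ is a
compactification of $\CC^5$ with $b_2=1$. Indeed, $Z$ contains $\CC^3$, and $\cN$ is trivial over it.
\end{remark}

\begin{remark}
A smooth intersection $T$ of two members of $|L|$ is a Calabi--Yau threefold with $\Pic(T)=\ZZ L$
and $L^3=71$. Since $h^0(T,L)=20$, Riemann--Roch gives $c_2(T)\cdot L=98$. Its Euler number is
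$c_1c_3(Y)-98=-84$, so $h^{2,1}(T)=43$.
\end{remark}

Two natural questions are not settled here. The first is whether the derived category of $Y$ contains
a K3 category, as it does for cubic and Gushel--Mukai fourfolds. The second is whether the
hyperk\"ahler fourfold of degree $14$ with the same period as a general $Y$ can be realized as a
moduli space of curves or sheaves on $Y$.

\begin{thebibliography}{BFGMP}

\bibitem[BFGMP]{BFGMP}
V.~Benedetti, A.~Fay, J.~Gu\'er\'e, L.~Manivel, and N.~Perrin,
\emph{An atomic criterion for irrationality without quantum computations}, arXiv:2607.26718.

\bibitem[BFMT]{BFMT}
M.~Bernardara, E.~Fatighenti, L.~Manivel, and F.~Tanturri,
\emph{Fano fourfolds of K3 type}, arXiv:2111.13030.

\bibitem[BB]{BB}
A.~Bia{\l}ynicki-Birula,
\emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973), 480--497.

\bibitem[DIM]{DIM}
O.~Debarre, A.~Iliev, and L.~Manivel,
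\emph{Special prime Fano fourfolds of degree 10 and index 2}, arXiv:1302.1398.

\bibitem[DM]{DM}
O.~Debarre and E.~Macr\`i,
\emph{On the period map for polarized hyperk\"ahler fourfolds}, arXiv:1704.01439.

\bibitem[Fae]{Fae}
D.~Faenzi,
\emph{Even and odd instanton bundles on Fano threefolds of Picard number one},
Manuscripta Math. \textbf{144} (2014), 199--239.

\bibitem[Fra]{Fra}
A.~Frassineti,
\emph{Prime Fano fourfolds in classical and generalized Grassmannians}, arXiv:2609.09310.

\bibitem[FHI1]{FHI1}
T.~Fukuoka, W.~Hara, and D.~Ishikawa,
\emph{Rank two weak Fano bundles on del Pezzo threefolds of degree five}, arXiv:2105.10768.

\bibitem[FHI2]{FHI2}
T.~Fukuoka, W.~Hara, and D.~Ishikawa,
\emph{Rank two weak Fano bundles on Fano threefolds of Picard rank one}, arXiv:2505.03263.

\bibitem[Has]{Has}
B.~Hassett,
\emph{Special cubic fourfolds}, Compositio Math. \textbf{120} (2000), 1--23.

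\bibitem[K\"uc]{Kue}
O.~K\"uchle,
\emph{On Fano 4-folds of index 1 and homogeneous vector bundles over Grassmannians},
Math. Z. \textbf{218} (1995), 563--575.

\bibitem[Kuz1]{Kuz12}
A.~Kuznetsov,
\emph{Instanton bundles on Fano threefolds}, arXiv:1203.3975.

\bibitem[Kuz2]{Kuz16}
A.~Kuznetsov,
\emph{K\"uchle fivefolds of type c5}, Math. Z. \textbf{284} (2016), 1245--1278.

\bibitem[KP]{KP}
A.~Kuznetsov and Yu.~Prokhorov,
\emph{Prime Fano threefolds of genus 12 with a $\Gm$-action and their automorphisms},
\'Epijournal G\'eom. Alg\'ebrique \textbf{2} (2018), Article~3.

\bibitem[KPS]{KPS}
A.~Kuznetsov, Yu.~Prokhorov, and C.~Shramov,
\emph{Hilbert schemes of lines and conics and automorphism groups of Fano threefolds},
Jpn. J. Math. \textbf{13} (2018), 109--185.

\bibitem[LW]{LW}
A.~Libgober and J.~Wood,
\emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types},
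J. Differential Geom. \textbf{32} (1990), 139--154.

\bibitem[Nik]{Nik}
V.~Nikulin,
\emph{Integral symmetric bilinear forms and some of their applications},
Math. USSR Izv. \textbf{14} (1980), 103--167.

\bibitem[ORSW]{ORSW}
G.~Occhetta, E.~Romano, L.~Sol\'a Conde, and J.~Wi\'sniewski,
\emph{Small modifications of Mori dream spaces arising from $\CC^*$-actions},
Eur. J. Math. \textbf{8} (2022), 1072--1104.

\bibitem[Orl]{Orl}
D.~Orlov,
\emph{Exceptional set of vector bundles on the variety $V_5$},
Moscow Univ. Math. Bull. \textbf{46} (1991), no.~5, 48--50.

\bibitem[Tel]{Tel}
C.~Teleman,
\emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000), 1--43.

\bibitem[Voi]{Voi}
C.~Voisin,
\emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[W{\l}o]{Wlo}
J.~W{\l}odarczyk,
\emph{Birational cobordisms and factorization of birational maps},
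J. Algebraic Geom. \textbf{9} (2000), 425--449.

\bibitem[Wu]{Wu}
S.~Wu,
\emph{On the instanton complex of holomorphic Morse theory},
Comm. Anal. Geom. \textbf{11} (2003), 775--807.

\end{thebibliography}

\end{document}
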